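\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\ord}{ord}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
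\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\title{The Tate conjecture implies the Beilinson--Bloch conjecture over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Tate conjecture over $\F_p$, in its form concerning the poles of zeta functions, implies the Beilinson--Bloch conjecture for all smooth projective varieties over all global fields of characteristic $p$. If cycles are taken with $\ell$-adic coefficients, the two conjectures are equivalent. The earlier criteria of Jannsen and Broe also assume that the cycle class map is injective over finite fields, as conjectured by Beilinson. We show that this conjecture, and hence Parshin's conjecture, is a consequence of Tate's.

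The main step is to prove that if homological and numerical equivalence agree over $\F_p$, then every Chow motive over a finite field of characteristic $p$ is finite-dimensional. For this we carry out Laumon's construction of automorphic sheaves in the category of motives.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The conjectures of Tate, Beilinson and Bloch}
Fix distinct primes $p$ and $\ell$. Let $X$ be a smooth variety over a finite field of characteristic $p$, and let $\CH^i(X)$ be its Chow group with rational coefficients. Cycle classes are fixed by the geometric Frobenius $F$, so there is a map
\begin{equation}\label{eqCl}
\CH^i(X)\otimes_\Q\Q_\ell\longrightarrow H^{2i}(\ol X,\Q_\ell(i))^{F\sim1}
\end{equation}
to the generalized eigenspace of the eigenvalue $1$. We will use two conjectural statements.
\begin{itemize}
\item[$T(p)$:] The map \eqref{eqCl} is surjective for all smooth projective $X$ over $\F_p$ and all $i$.
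\item[$D(p)$:] Numerical and $\ell$-adic homological equivalence agree on all smooth projective $X$ over $\F_p$.
\end{itemize}
The first is the Tate conjecture, including the semisimplicity of the eigenvalue $1$. By \cite[Theorem 2.9]{Tat94}, it is equivalent to the assertion that the order of the pole of $\zeta(X,s)$ at $s=i$ is always the rank of the group of codimension-$i$ cycles modulo numerical equivalence. It implies the standard conjecture $D(p)$, by Poincar\'e duality. Neither statement mentions rational equivalence. The injectivity of \eqref{eqCl} is a separate conjecture, due to Beilinson \cite{Bei87}.

Now let $X$ be a smooth projective variety over a global field $K$ of characteristic $p$, and let $\CH^i(X)_0$ be the group of homologically trivial classes. The Beilinson--Bloch conjecture (\cite{Bei87}, \cite{Blo84}) is the equality
\begin{equation}\label{eqBB}
\dim_\Q\CH^i(X)_0=\ord_{s=i}L(H^{2i-1}(X_{\ol K},\Q_\ell),s).
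\end{equation}
Building on work of Jannsen \cite[Theorem 12.16]{Jan90}, Broe \cite[Theorem 1.1]{Bro25a} gave a criterion for \eqref{eqBB}. Its hypothesis is that \eqref{eqCl} be bijective for the total space of a smooth projective model of $X$ over an affine curve. It thus combines the conjectures of Tate and Beilinson, both for an open variety. Our main result is that the Tate conjecture for projective varieties is enough.

\begin{thm}[Theorems \ref{thmBeilinson} and \ref{thmBB}]\label{thmMain}
Assume $T(p)$.
\begin{enumerate}[(i)]
\item The map \eqref{eqCl} is bijective for every smooth variety over a finite field of characteristic $p$. In particular, rational and numerical equivalence agree on the projective ones.
\item The Beilinson--Bloch conjecture holds in every codimension, for every smooth projective variety over every global field of characteristic $p$.
\end{enumerate}
\end{thm}

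There is a converse. By the Beilinson--Bloch conjecture \emph{with $\ell$-adic coefficients} we mean \eqref{eqBB} with its left side replaced by the $\Q_\ell$-dimension of the kernel of the cycle class map on $\CH^i(X)\otimes\Q_\ell$.

\begin{thm}[Theorem \ref{thmEquiv}]\label{thmEquivIntro}
The following are equivalent:
\begin{enumerate}[(i)]
\item $T(p)$ holds;
\item the Beilinson--Bloch conjecture with $\ell$-adic coefficients holds over all global fields of characteristic $p$;
\item the Beilinson--Bloch conjecture holds over all global fields of characteristic $p$, and $D(p)$ holds.
\end{enumerate}
\end{thm}

This extends to all codimensions the equivalence between the Tate conjecture for divisors over finite fields and the Birch and Swinnerton-Dyer conjecture over function fields, for which see \cite{Gei21} and \cite{Bro25a}.

Theorem \ref{thmMain}(i) also removes Beilinson's conjecture from the hypotheses of other conditional results. Combined with \cite[Theorems 3.3 and 3.4]{Gei98} and \cite[Section 6]{Bro25a}, it gives the following.

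\begin{cor}
Assume $T(p)$.
\begin{enumerate}[(i)]
\item Parshin's conjecture holds: $K_a(X)\otimes\Q=0$ for $a>0$ and $X$ smooth and projective over a finite field of characteristic $p$.
\item The Milnor and Quillen $K$-groups of any field of characteristic $p$ agree rationally.
\item Moonen's question has a positive answer in characteristic $p$: if $E$ is an ordinary elliptic curve with complex multiplication by a field $L$, over any field of characteristic $p$, then $\CH^i(\otimes_L^g\mf h^1(E))=0$ for $g\ge1$ and $i\ne g$.
\end{enumerate}
\end{cor}

\begin{rem}
The method of Soul\'e \cite{Sou84}, Geisser \cite{Gei98} and Kahn \cite{Kah03} derives Beilinson's conjecture from Tate's for a variety whose motive is already known to be finite-dimensional. This includes abelian varieties, for which a proof of the Tate conjecture has been announced in \cite{OAI26}; we do not use that result. Further cases of \eqref{eqBB}, for some pencils of cubics, are proved in \cite{Bro25b}. For general varieties the conjectures of Tate and Beilinson have been assumed side by side, as in \cite{Kah23} and \cite{BS24}. To our knowledge it was not known that the first implies the second.
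\end{rem}

\begin{rem}
Our results have three limitations. First, they are implications between conjectures about all varieties. To treat one variety we apply $D(p)$ to auxiliary varieties of much larger dimension, so we obtain no new unconditional case of \eqref{eqBB}. Second, we are not able to remove the semisimplicity of the eigenvalue $1$ from $T(p)$. Third, we are not able to remove $D(p)$ from Theorem \ref{thmEquivIntro}(iii).
\end{rem}

\subsection{Finite-dimensionality}
Most of the paper is devoted to the following theorem, which deduces the conjecture of Kimura \cite{Kim05} and O'Sullivan over finite fields from a standard conjecture.

\begin{thm}[Theorem \ref{thmKimura}]\label{thmKimuraIntro}
Assume $D(p)$. Then the Chow motive of every smooth projective variety over a finite field of characteristic $p$ is finite-dimensional.
\end{thm}

The difficulty is to prove that a motive is zero when its cohomology is zero. Call a pure motivic sheaf \emph{good} if its homologically trivial endomorphisms are nilpotent. A good sheaf with zero realization is zero. The Fourier transform preserves goodness, because it is an equivalence of categories. Under $D(p)$, so does restriction to an open subset. The second observation is a sheaf-theoretic form of an argument of Voisin \cite{Voi13}, who used a standard conjecture to relate the generalized Hodge and Bloch conjectures for complete intersections.

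Fourier transforms and open restrictions are the operations by which Drinfeld \cite{Dri83} and Laumon \cite{Lau87} pass from the symmetric powers of a local system of rank $r$ on a curve to a sheaf on a moduli space of rank $r$ bundles; see also \cite{FGV02}. We perform their construction on a motivic sheaf $W$ over $\A^1$ with finite-dimensional stalks, using a level structure at infinity, and we continue it to rank $r+1$. By Lafforgue's theorem \cite{Laf02}, the realization of the resulting motive vanishes on a large open set. By goodness, the motive itself vanishes there. We deduce that the cohomology of a sufficiently ramified twist of $W$ is a finite-dimensional motive. This allows an induction on the number of variables in an exponential sum. A specialization argument and Deligne's gcd theorem, used much as by Katz--Messing \cite{KM74}, then lead to Theorem \ref{thmKimuraIntro}.

\subsection*{Structure of the paper}
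Section \ref{secMot} collects facts on motivic sheaves, and Section \ref{secGood} introduces good motives. Section \ref{secLaumon} contains the main construction. Theorem \ref{thmKimuraIntro} is proved in Section \ref{secFd}, and Theorems \ref{thmMain} and \ref{thmEquivIntro} in Section \ref{secBB}.

\subsection*{Notation and conventions}
Schemes are separated and of finite type over a field of characteristic $p$. A bar denotes base change to an algebraic closure. A variety over a finite field of characteristic $p$ is also a variety over $\F_p$, so $T(p)$ and $D(p)$ imply the same statements over any such field. We put $\Lambda=\Q_\ell(\zeta_p)$ and fix a nontrivial character $\psi:\F_p\to\Lambda^\times$. Motives and $\ell$-adic sheaves have coefficients in $\Lambda$. An affine bundle is a torsor under a vector bundle.

\section{Motivic sheaves}\label{secMot}

\subsection{Six operations and weights}
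Let $\DM(Y)$ be the category of constructible Beilinson motives on $Y$ \cite{CD19}. We write $\one$ for its unit and $M\langle i\rangle$ for $M(i)[2i]$. The two direct images to the base field are written $R\Gamma(Y,-)$ and $R\Gamma_c(Y,-)$. We use the following known properties.
\begin{enumerate}[(M1)]
\item The six operations satisfy the usual base change, projection, localization and duality formulas. Pullback along an affine bundle is fully faithful \cite{CD19}. The $\ell$-adic realization commutes with the six operations \cite[Section 7.2]{CD16}.
\item Extension of the base field is faithful. An object or a morphism which vanishes at a generic point of $Y$ vanishes on a neighborhood of that point. Hence an object whose geometric stalks all vanish is zero \cite{CD19}.
\item There is a bounded weight structure on $\DM(Y)$ (\cite{Heb11}, \cite{Bon14}). The objects of weight zero are the summands of sums of objects $f_*\one\langle i\rangle$, with $f$ proper and of regular source. There are no nonzero maps from weights $\le0$ to weights $\ge1$. The functors $f^*,f_!$ preserve weights $\le0$, the functors $f^!,f_*$ preserve weights $\ge0$, and smooth pullback preserves both.
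\end{enumerate}
Over a finite field, the objects of weight zero form the category of Chow motives, with $\mf h(X)=R\Gamma(X,\one)$. If $Y$ is defined over a finite field, realization respects weights \cite{Del80}. For such $Y$, a morphism in $\DM(Y)$ is \emph{homologically trivial} if its realization on $\ol Y$ is zero.

\subsection{Even and odd morphisms}
We call a morphism $\phi$ of motives over a field \emph{even} if $\bigwedge^d\phi=0$ for some $d$, and \emph{odd} if $\Sym^d\phi=0$ for some $d$. We also say that it has parity $0$ or $1$ modulo $2$. An object is even or odd if its identity is. It is \emph{finite-dimensional} if it is the sum of an even and an odd object. Finite-dimensional objects are stable under sums, summands and tensor products. We recall the nilpotence theorem.

\begin{prop}[{\cite[Proposition 7.5]{Kim05}, \cite[Proposition 9.1.14]{AK02}}]\label{propNil}
An endomorphism of a finite-dimensional object which has zero $\ell$-adic realization is nilpotent.
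\end{prop}

\begin{lem}\label{lemIdeal}
The even morphisms form a two-sided ideal, and so do the odd morphisms. If $\id_M$ is the sum of an even and an odd morphism, then $M$ is finite-dimensional.
\end{lem}
\begin{proof}
Stability under composition is clear. Stability under sums holds because $\bigwedge^d(\phi+\phi')$ is a sum of maps factoring through the $\bigwedge^i\phi\otimes\bigwedge^{d-i}\phi'$, and likewise for symmetric powers.

Suppose $\id_M=\phi_++\phi_-$. Then $\eta=\phi_+(1-\phi_+)$ is both even and odd. Every partition of a large integer $d$ has a long row or a long column, so $\eta^{\otimes d}=0$. Composing with a cyclic permutation and taking a partial trace gives $\eta^d=0$. Hence $M=M_+\oplus M_-$, with $\phi_\pm$ restricting to an automorphism of $M_\pm$. So $M_+$ is even and $M_-$ is odd.
\end{proof}

\subsection{Artin--Schreier motives}
For a function $g$ on $Y$, let $\mc L(g)$ be the $\psi$-summand of the direct image of $\one$ under the cover $y^p-y=g$. Then $\mc L(g+g')\cong\mc L(g)\otimes\mc L(g')$, tensoring with $\mc L(g)$ preserves weights, and $R\Gamma_c(\A^1,\mc L(t))=R\Gamma(\A^1,\mc L(t))=0$. The next three statements are motivic versions of familiar facts on $\ell$-adic sheaves (\cite{KL85}, \cite[Section 8]{Del74}).

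\begin{lem}\label{lemClean}
Let $z$ be a function on $Y$, let $M\in\DM(Y[1/z])$, let $\delta\ge1$, and let $u$ be the coordinate on $\A^1$. The extensions $j_!$ and $j_*$ of $M\otimes\mc L(u/z^\delta)$ to $Y\times\A^1$ agree.
\end{lem}
\begin{proof}
Let $C$ be the restriction of the $*$-extension to $z=0$. Let $a\in\mathbb G_a$ act by $u\mapsto u+az^\delta$. This action multiplies $M\otimes\mc L(u/z^\delta)$ by $\mc L(a)$, and it is trivial on $z=0$. Smooth base change gives $C\boxtimes\one\cong C\boxtimes\mc L(a)$. Integrating over $a$ with compact supports gives $C\langle-1\rangle=0$.
\end{proof}

For a vector bundle $V\to Y$, let $p_1,p_2$ be the projections from $V\times_YV^\vee$. The Fourier transform of $M\in\DM(V)$ is $\widehat M=p_{2!}(p_1^*M\otimes\mc L(\langle x,\xi\rangle))$. It commutes with base change on $Y$ and with realization.

\begin{cor}\label{corFourier}
The Fourier transform is an equivalence. It is unchanged if $p_{2!}$ is replaced by $p_{2*}$, and it preserves weight zero.
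\end{cor}
\begin{proof}
The usual proof of Fourier inversion uses only (M1) and the properties of $\mc L$ listed above. For the second claim, compactify $V$ to $\PP(V\oplus\mc O)$. Near a boundary point the pairing has the form $u/z$, where $z$ defines the boundary and $u$ can be taken as one of the fiber coordinates of $V^\vee$. So Lemma \ref{lemClean} applies. The last claim follows from the second and (M3).
\end{proof}

\begin{cor}\label{corDeligne}
Let $B$ be smooth and let $f:\A^N_B\to B$ be the projection. Suppose that
\[
g=\mu(x_1^\delta+\dots+x_N^\delta)+(\text{terms of degree}<\delta),
\]
where $\mu$ is invertible on $B$ and $p\nmid\delta$. Then $f_!\mc L(g)\to f_*\mc L(g)$ is an isomorphism, and so $f_!\mc L(g)$ has weight zero.
\end{cor}
\begin{proof}
Let $u(x,z)$ be the homogenization of $g$. On the smooth cover $(\A^{N+1}-0)\times B$ of $\PP^N_B$, we have $g=u/z^\delta$, and the map $(u,z)$ to $\A^2$ is smooth along $z=0$. Apply smooth base change and Lemma \ref{lemClean}.
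\end{proof}

\section{Good motives}\label{secGood}
In this section the base field $k$ is finite. For $T\in\DM(k)$, we write $H^0(T)$ for the degree zero cohomology of the realization, and $H^0(T)_{w=0}$ for its part of Frobenius weight zero.

Under $D(p)$, the category of homological motives over $k$ is abelian and semisimple \cite{Jan92}, and its realization functor is exact and faithful. This is the only consequence of $D(p)$ used before Section \ref{secBB}.

\begin{lem}\label{lemPres}
Let $T\in\DM(k)$ have weights $\ge0$. There is a map $A\to T$ from a Chow motive whose cone has weights $\ge1$. For any such map there is a map of Chow motives $A'\to A$ giving exact sequences
\begin{gather*}
\Hom(\one,A')\to\Hom(\one,A)\to\Hom(\one,T)\to0,\\
H^0(A')\to H^0(A)\to H^0(T)_{w=0}\to0.
\end{gather*}
\end{lem}
\begin{proof}
The first claim is the existence of weight decompositions. The cohomological functors $\Hom(\one,-)$ and $H^0(-)_{w=0}$ vanish on objects of weights $\ge1$, so they turn $A\to T$ into a surjection. The fiber of $A\to T$ has weights $\ge0$, and we obtain $A'$ by applying the first claim to it.
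\end{proof}

\begin{defn}
A motive $M\in\DM(Y)$ is \textbf{good} if it has weight zero and its homologically trivial endomorphisms are nilpotent.
\end{defn}

\begin{prop}\label{propGood}
Let $M\in\DM(Y)$ have weight zero, and let $j:U\to Y$ be an open immersion.
\begin{enumerate}[(i)]
\item If every geometric stalk of $M$ is finite-dimensional, then $M$ is good.
\item Goodness is preserved by passage to summands, by direct image under a closed immersion, by pullback to an affine bundle, and by the Fourier transform.
\item The map $\End(M)\to\End(j^*M)$ is surjective.
\item Assume $D(p)$. If $M$ is good, then so is $j^*M$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $i$ be the closed immersion complementary to $j$.

For (i), let $\phi$ be homologically trivial. It is nilpotent at each geometric point, by Proposition \ref{propNil}. By (M2) and noetherian induction, we may choose $U$ so that $j^*\phi^a=0$ and $i^*\phi^b=0$ for some $a,b$. Then $\phi^a$ factors through $M\to i_*i^*M$, and so $\phi^{a+b}=0$.

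For (ii), the case of summands is clear. The three functors preserve weight zero, commute with realization, and are fully faithful both on motives and on $\ell$-adic complexes.

For (iii) and (iv), put $T=R\Gamma(Y,\underline{\Hom}(M,M))$ and $T_U=R\Gamma(U,\underline{\Hom}(j^*M,j^*M))$. For a Chow motive $A$ over $k$ and $c>0$, we have $\Hom(A,T[c])=\Hom(A\otimes M,M[c])=0$. So $T$ has weights $\ge0$. The same argument applies to $T_U$, and to the fiber $R\Gamma(Y-U,\underline{\Hom}(i^*M,i^!M))$ of $T\to T_U$. Choose $A\to T$ as in Lemma \ref{lemPres}. The cone of the composite $A\to T_U$ then also has weights $\ge1$. Hence every $\phi\in\End(j^*M)=\Hom(\one,T_U)$ comes from some $x\in\Hom(\one,A)$. This proves (iii).

Let $f:A'\to A$ be the map given by Lemma \ref{lemPres} for $A\to T_U$. If $\phi$ is homologically trivial, the class of $x$ lies in the image of $H^0(f)$. By semisimplicity there is $x'\in\Hom(\one,A')$ such that $x-fx'$ is homologically trivial. The image of $x-fx'$ in $\End(M)$ is a homologically trivial lift of $\phi$. It is nilpotent, and therefore so is $\phi$.
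\end{proof}

\section{Laumon's construction for motives}\label{secLaumon}

The aim of this section is the following theorem. We write $t$ for the coordinate on $\A^1$, and $z=1/t$.

\begin{thm}\label{thmStep}
Assume $D(p)$. Let $S$ be a smooth $\F_p$-scheme, and let $W\in\DM(\A^1\times S)$ satisfy the following conditions:
\begin{enumerate}[(a)]
\item for every $d$, the external tensor power $W^{\boxtimes d}\in\DM(\A^d\times S)$, formed over $S$, has weight zero;
\item every geometric stalk of $W$ is finite-dimensional;
\item the realization of $W$ is $\mc V[-w]$, where $\mc V$ is lisse of rank $r\ge1$ and is absolutely irreducible on every geometric fiber over $S$.
\end{enumerate}
Let $m$ be sufficiently large and prime to $p$. Then for every geometric point $\sigma:\Spec\kappa\to S$ and every $\lambda\in\kappa^\times$, the motive $R\Gamma_c(\A^1_\kappa,W_\sigma\otimes\mc L(\lambda t^m))$ has parity $w+1$.
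\end{thm}

The Artin conductors at $\infty$ of the sheaves $\mc V_\sigma$ are bounded, by the Grothendieck--Ogg--Shafarevich formula and the constructibility of Euler characteristics. Let $\nu\ge2$ be a bound. For the rest of the section we fix
\[
n=r+1,\qquad m\ge(n+1)\nu\ \text{ prime to }p,\qquad d=(n+1)m.
\]
Let $\mathsf e\in\Q[\mf S_d]$ be the projector attached to the character $\mathrm{sgn}^w$. We must show that $\mathsf e$ kills the $d$-th tensor power of the motive in the theorem. Let $W^{(d)}$ be the summand cut out by $\mathsf e$ in the direct image of $W^{\boxtimes d}$ on $\Sym^d\A^1\times S$.

\subsection{Framed sheaves}
On $\PP^1$, put $\Omega=\omega(\nu\infty)$, and trivialize it near $\infty$ by $t^{\nu-2}dt$. For $0\le j\le n$ put $\mc A_j=\Omega^{j-n}$. Thus $-n\nu\le\deg\mc A_j\le0$ and $\mc A_n=\mc O$.

\begin{defn}
A \textbf{framed sheaf} of rank $j$ is a globally generated coherent sheaf $\mc M$ on $\PP^1$ of degree $d+\sum_{i=1}^j\deg\mc A_i$, locally free of rank $j$ near $\infty$, together with a basis $e_1,\dots,e_j$ of its restriction to the divisor $\nu\infty$. A \textbf{marking} of $\mc M$ is a map $s:\mc A_j\to\mc M$ which restricts to $e_1$ on $\nu\infty$. In families, we require $\mc M$ to be flat and fiberwise globally generated.
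\end{defn}

If $s$ is a marking, then $\mc M/s$ is a framed sheaf of rank $j-1$, with basis $e_2,\dots,e_j$. The framing splits $\mc M\to\mc M/s$ over $\nu\infty$. To give $(\mc M,s)$ is therefore to give the framed sheaf $\mc M/s$ together with a class
\begin{equation}\label{eqXi}
\xi\in\Ext^1(\mc M/s,\mc A_j(-\nu\infty))=\Hom(\mc A_{j-1},\mc M/s)^\vee,
\end{equation}
subject to the open condition that $\mc M$ be globally generated. The equality is Serre duality.

To avoid stacks, we add generators. Put $\mc E=\mc O(-n\nu)^{\oplus(d+n+2)}$. Let $Y_j$ be the product with $S$ of the scheme of framed sheaves $\mc M$ of rank $j$ equipped with a surjection $\mc E\to\mc M$. The spaces $\Hom(\mc A_j,\mc M)$ form a vector bundle $\HH_j$ over $Y_j$. For $j\ge1$, the markings form a closed subscheme $Y_j'\subseteq\HH_j$. By \eqref{eqXi} there are maps
\[
q_j:Y'_j\to\HH_{j-1}^\vee.
\]

\begin{lem}\label{lemTower}
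The map $q_j$ identifies $Y_j'$ with an open subscheme of an affine bundle over $\HH_{j-1}^\vee$. Its image contains every point at which the extension $\mc M$ is globally generated.
\end{lem}
\begin{proof}
The extensions in \eqref{eqXi} have no nontrivial automorphisms, since $\mc M/s$ is globally generated and $\mc A_j(-\nu\infty)$ has negative degree. As $\Ext^1(\mc E,\mc A_j)=0$, the lifts of $\mc E\to\mc M/s$ to $\mc M$ form a torsor under $\Hom(\mc E,\mc A_j)$. Surjectivity of the lift is an open condition, which proves the first claim.

Each fiber of $\mc M/s$ has dimension at most $h^0(\mc M/s)\le d+n$, and $\mc E^\vee\otimes\mc A_j$ is globally generated. So the lifts which fail to be surjective at a given point of $\PP^1$ have codimension at least two. A general lift is therefore surjective.
\end{proof}

\subsection{The motives $\mc F_j$}
A framed sheaf $\mc T$ of rank zero is a torsion sheaf of length $d$ on $\A^1$. Given a family of these over an $S$-scheme $B$, let $\pi:\widetilde B\to B$ be the scheme of complete flags of quotients of $\mc T$. Let $\rho:\widetilde B\to\A^d\times S$ record the supports of the graded pieces. For families of framed sheaves and markings, define motives on the base by
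\begin{align*}
\mc G_0(\mc T)&=\pi_*\rho^*W^{\boxtimes d},\qquad \mc G_1(\mc M,s)=\mc G_0(\mc M/s),\\
\mc G_j(\mc M,s)&=\int_{s'}\mc G_{j-1}(\mc M/s,s')\otimes\mc L(\langle\xi,s'\rangle)\qquad(j\ge2).
\end{align*}
The integral denotes direct image with compact supports from the scheme of markings $s'$ of $\mc M/s$. These motives commute with base change and do not involve the surjection from $\mc E$. We write $\mc G_0\in\DM(Y_0)$ and $\mc G_j\in\DM(Y'_j)$ for their values on the universal families.

Let $Y_0^{\mathrm{cyc}}\subseteq Y_0$ be the dense open set where $\mc T$ is cyclic. Over it, $\pi$ is a base change of $\A^d\to\Sym^d\A^1$. So the pullback of $W^{(d)}$ is a summand of $\mc G_0$ on this set.

\begin{lem}\label{lemLaumon}
This summand extends to a good summand $\mc F_0$ of $\mc G_0$. Over each point $\sigma$ of $S$, the realization of $\mc F_0[wd]$ is Laumon's sheaf attached to $\mc V_\sigma$.
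\end{lem}
\begin{proof}
For $B=Y_0$, the map $\rho$ is an iterated projective bundle and $\pi$ is proper. So $\mc G_0$ has weight zero by (a). A reduced geometric fiber of $\pi$ is a disjoint union of products of Springer fibers, on each of which $\rho$ is constant. Springer fibers have affine pavings \cite{Spa76}, so their motives are sums of objects $\one\langle-i\rangle$. By (b), the stalks of $\mc G_0$ are finite-dimensional. Hence $\mc G_0$ is good by Proposition \ref{propGood}(i).

The map $\pi$ is small \cite[Section 3.3]{Lau87}. Up to shift, the realization of $\mc G_0$ is thus the intermediate extension of its restriction to $Y_0^{\mathrm{cyc}}$. It follows that the kernel of
\[
\End(\mc G_0)\to\End(\mc G_0|_{Y_0^{\mathrm{cyc}}})
\]
is homologically trivial, and so is a nil ideal. The map is surjective by Proposition \ref{propGood}(iii), so the idempotent $\mathsf e$ lifts. In the realization, the lift is the projector onto the $\mf S_d$-invariants of $R\pi_*\rho^*\mc V^{\boxtimes d}$. These invariants are by definition Laumon's sheaf.
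\end{proof}

Let $\mc F_1\in\DM(Y'_1)$ be the pullback of $\mc F_0$ along $Y'_1\to\HH_0^\vee\to Y_0$. For $1\le j<n$, extend $\mc F_j$ by zero to $\HH_j$, and put
\[
\mc F_{j+1}=q_{j+1}^*\widehat{\mc F_j}\in\DM(Y'_{j+1}).
\]
By induction, $\mc F_j$ is a summand of $\mc G_j$. By Proposition \ref{propGood} and Lemmas \ref{lemTower} and \ref{lemLaumon}, \emph{every $\mc F_j$ is good}.

\subsection{The trace function}
The next lemma is the computation of \cite{FGKV98}, with a level structure at $\infty$ added.

\begin{lem}\label{lemTrace}
Let $k$ be a finite field, and consider a point of $Y_r(k)$ at which $\mc M$ is locally free. The trace of Frobenius on the realization of $\mc F_r$ is the same at all $k$-rational markings $s$ of $\mc M$.
\end{lem}
\begin{proof}
Let $\sigma\in S(k)$ be the image of the point, and let $K=k(t)$. In $\GL_r$, let $U$ be the upper unipotent subgroup and $P$ the stabilizer of the first basis vector. Put
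\[
J=1+z^\nu M_r(\mc O_\infty),\qquad y=\diag(z^{\nu-2},z^{2(\nu-2)},\dots,z^{r(\nu-2)}).
\]

\emph{Step 1: unfolding.} By the Lefschetz trace formula, the trace is $(-1)^{wd}$ times
\begin{equation}\label{eqSum}
\sum\psi\Big(\Tr_{k/\F_p}\sum_{j=2}^r\langle\xi_j,s_{j-1}\rangle\Big)\,\tau(\mc M_0).
\end{equation}
The sum is over sequences $s=s_r,s_{r-1},\dots,s_1$, where $\mc M_r=\mc M$, $s_j$ is a marking of $\mc M_j$ with class $\xi_j$, and $\mc M_{j-1}=\mc M_j/s_j$. The function $\tau$ is the trace function of Laumon's sheaf. It is multiplicative over the points of the support.

Trivialize $\Omega$ on $\A^1$ by $dt$, and identify the generic fiber of $\mc M$ with $K^r$ so that $s$ is the first basis vector. Then $\mc M$ is described by an adelic matrix $g$: its completion at a place $x$ is $g_x\mc O_x^r$, and the columns of $g_\infty$ lift the framing. Since $s$ is a marking,
\begin{equation}\label{eqDomain}
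g_x\mc O_x^r\text{ contains the first basis vector for }x\ne\infty,\qquad g_\infty\in P(K_\infty)\,y\,J.
\end{equation}
These conditions are stable under left multiplication by $P(K)$.

At the generic point, a sequence $(s_j)$ gives a complete flag with bases of its graded pieces, that is, a coset $\gamma\in U(K)\backslash P(K)$. The sequence is determined by $\gamma$ and the subsheaf $\ker(\mc M\to\mc M_0)$. After $g$ is replaced by $\gamma g$, this subsheaf is given by arbitrary lattices $u_x\mc O_x^r\subseteq\gamma g_x\mc O_x^r$ with $u_x\in U(K_x)$, for $x\ne\infty$. The condition at $\infty$ is that $\gamma g_\infty\in u_\infty yJ$ for some $u_\infty\in U(K_\infty)$. The classes $\langle\xi_j,s_{j-1}\rangle\in H^1(\PP^1,\omega)$ are represented by the adeles $u_{i,i+1}dt$, up to a common sign. So the character in \eqref{eqSum} is $\prod_x\Psi_x(u_x)$, where
\[
\Psi_x(u)=\psi\Big(\pm\Tr_{k(x)/\F_p}\res_x\sum_iu_{i,i+1}\,dt\Big).
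\]
Hence \eqref{eqSum} equals
\begin{equation}\label{eqPoincare}
\sum_{\gamma\in U(K)\backslash P(K)}\ \prod_x f_x(\gamma g_x).
\end{equation}
Here $f_\infty$ is supported on $U(K_\infty)yJ$ and takes the value $\Psi_\infty(u)$ on $uyJ$. For $x\ne\infty$,
\[
f_x(h)=\sum_{\substack{u\in U(K_x)/U(\mc O_x)\\ u\mc O_x^r\subseteq h\mc O_x^r}}\Psi_x(u)\,\tau(h\mc O_x^r/u\mc O_x^r).
\]

\emph{Step 2: the finite places.} Let $q_x$ be the residue cardinality and $\varpi$ a uniformizer at $x\ne\infty$. Let $\beta_x$ be the set of Frobenius eigenvalues of $\mc V_\sigma$ at $x$. By \cite[Th\'eor\`eme 3.3.8]{Lau87} and \cite[Sections 4--5]{FGKV98},
\[
f_x\big(\diag(\varpi^{-\mu_r},\dots,\varpi^{-\mu_1})\big)=q_x^{\sum(i-1)\mu_i}\,\mathsf s_\mu(\beta_x)
\]
if $\mu_1\ge\dots\ge\mu_r\ge0$, and the left side is zero otherwise. Here $\mathsf s_\mu$ is the Schur polynomial.

By (c) and \cite[Th\'eor\`eme VI.9]{Laf02}, there is a cuspidal automorphic representation $\Pi$ of $\GL_r$ over $K$ whose Satake parameters at every $x\neq\infty$ are $q_x^{(1-r)/2}\beta_x^{-1}$. Its conductor at $\infty$ is that of $\mc V_\sigma$ \cite[Corollaire VII.5]{Laf02}, and so is at most $\nu$. Let $\Wh_x$ be the normalized spherical $\Psi_x$-Whittaker function of $\Pi_x$. Shintani's formula \cite{Shi76} shows that $f_x(h)=\Wh_x(h)$ whenever $h\mc O_x^r$ contains the first basis vector.

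\emph{Step 3: the place $\infty$.} We construct a right $J$-invariant $\Psi_\infty$-Whittaker function $\Wh_\infty$ of $\Pi_\infty$ which agrees with $f_\infty$ on $P(K_\infty)yJ$. It is a variant of a Howe vector; compare \cite{Bar05}.

Put $\Psi'(u)=\Psi_\infty(yuy^{-1})$. On each superdiagonal entry this character has conductor $z^\nu\mc O_\infty$. Let $\theta$ be a nonzero $\Psi'$-Whittaker functional on $\Pi_\infty$. The essential vector of $\Pi_\infty$ is fixed by $J$, and it is not killed by the Whittaker functional of a character of conductor $\mc O_\infty$ (\cite{JPSS81}, \cite{Mat13}). Let $v_1$ be its translate by $\diag(z^{-\nu},\dots,z^{-r\nu})$. Then $v_1$ is fixed by the lower triangular matrices in $J$, and we may normalize so that $\theta(v_1)=1$. Put
\[
v=\int_{U(\mc O_\infty)}\Psi'(u)^{-1}\,uv_1\,du,\qquad \Theta(h)=\theta(hv),
\]
where $du$ has total mass one. By the Iwahori factorization of $J$, the average of $v_1$ over $U\cap J$ is $J$-invariant. As $U(\mc O_\infty)$ normalizes $J$, the vector $v$ is also $J$-invariant. Moreover $\Theta(1)=1$, and $\Theta(hu)=\Psi'(u)\Theta(h)$ for $u\in U(\mc O_\infty)$.

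Let $P_i$ be the stabilizer of the first $i$ basis vectors, so that $P_1=P$ and $P_r=1$. Suppose that $1\le i<r$, $h\in P_i(K_\infty)$ and $\Theta(h)\ne0$. After multiplying on the left by $U(K_\infty)$, we may write $h=\diag(1_i,h')$. For a row vector $b\in K_\infty^{r-i}$, let $u(b)\in U(K_\infty)$ be the identity matrix with $b$ placed at the end of row $i$. Then $hu(b)=u(bh'^{-1})h$. So $\Psi'(u(b))=\Psi'(u(bh'^{-1}))$ for all $b\in\mc O_\infty^{r-i}$. This says that the first column of $h'^{-1}$ is congruent modulo $z^\nu$ to the first basis vector, whence $h\in P_{i+1}(K_\infty)J$. By induction, the restriction of $\Theta$ to $P(K_\infty)J$ is supported on $U(K_\infty)J$. Since $y$ normalizes $P$, we can take $\Wh_\infty(h)=\Theta(y^{-1}h)$.

\emph{Step 4: conclusion.} By \eqref{eqDomain}, we may replace each $f_x$ in \eqref{eqPoincare} by $\Wh_x$. The result is the Fourier expansion at $g$ of a cusp form in $\Pi$ \cite{Sha74}. This form is left invariant under $\GL_r(K)$ and right invariant under $J\times\prod_{x\ne\infty}\GL_r(\mc O_x)$. Its value depends only on the framed bundle $\mc M$.
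\end{proof}

\begin{cor}\label{corVanish}
The motive $\mc F_n$ vanishes on the open set $Y^\circ\subseteq Y'_n$ where $\mc M/s$ is locally free and $\Hom(\mc M,\mc O)=0$.
\end{cor}
\begin{proof}
On $Y^\circ$, the map $s:\mc O\to\mc M$ does not split. By Serre duality, $\xi$ is nonzero on the space $\Hom(\mc A_r,(\mc M/s)(-\nu\infty))$. This space acts simply transitively on the markings of $\mc M/s$, if there are any. So by Lemma \ref{lemTrace}, the trace function of $\mc F_n$ vanishes at all points of $Y^\circ$ over finite fields. By Chebotarev's theorem, the realization of $\mc F_n|_{Y^\circ}$ has class zero in the Grothendieck group. It is pure, so its perverse cohomology sheaves have distinct weights and cannot cancel. The realization is therefore zero.

By Proposition \ref{propGood}(iv), $\mc F_n|_{Y^\circ}$ is good. Its identity is homologically trivial, hence nilpotent, hence zero.
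\end{proof}

\subsection{Special points}
We now work over a geometric point $\sigma:\Spec\kappa\to S$. Put $a=m+1-\nu$, so that $n\nu<a<m$.

\begin{defn}
A marked sheaf $(\mc M,s)$ of rank $j\ge2$ is \textbf{special} if $\mc M/s$ is locally free and there is a line subbundle $\mc N\subset\mc M$ with the following properties:
\begin{enumerate}[(i)]
\item $\mc M/\mc N$ has a filtration with graded pieces $\mc A_j(a\infty),\dots,\mc A_2(a\infty)$, of which the first is a subbundle;
\item modulo $\mc N$, the marking $s$ is the natural map $\mc A_j\to\mc A_j(a\infty)$.
\end{enumerate}
In rank one, $(\mc M,s)$ is special if $\mc M$ is a line bundle, and then we put $\mc N=\mc M$.
\end{defn}

For a special pair we have $\deg\mc N=d+\deg\mc A_1-(j-1)a\ge m$. So $\mc M$ is a successive extension of line bundles of positive degree. In particular, global generation is automatic, and special points of $Y_n'$ lie in $Y^\circ$.

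The vector space $G=\Hom(\mc A_j,\mc N(-m\infty))$ acts on the markings of $\mc M$ by translation. Let $\epsilon:G\to\kappa$ be the leading coefficient at $\infty$. It is a nonzero linear form, defined up to a scalar, with kernel $\Hom(\mc A_j,\mc N(-(m+1)\infty))$.

\begin{lem}\label{lemUp}
Let $(\mc M,s)$ be special of rank $j<n$. If $\xi\in\Hom(\mc A_j,\mc M)^\vee$ restricts on $G$ to a nonzero multiple of $\epsilon$, then the corresponding marked sheaf $(\mc M^+,s^+)$ of rank $j+1$ is special.
\end{lem}
\begin{proof}
Let $\mc K\subseteq\mc M^+$ be the preimage of $\mc N$, an extension of $\mc N$ by $\mc A_{j+1}$. For $c\ge0$, Serre duality gives
\[
\Ext^1(\mc N,\mc A_{j+1}(c\infty))=\Hom(\mc A_j,\mc N(-(c+\nu)\infty))^\vee.
\]
As $a+\nu=m+1$, the extension splits after pushout to $\mc A_{j+1}(a\infty)$, but not after pushout to $\mc A_{j+1}((a-1)\infty)$. Hence the natural map $\mc A_{j+1}\to\mc A_{j+1}(a\infty)$ extends to a surjection from $\mc K$. Its kernel is the required line subbundle of $\mc M^+$.
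\end{proof}

\begin{lem}\label{lemEigen}
Let $(\mc M,s)$ be a special point of $Y'_j$, with $j\ge2$. For some $c\in\kappa^\times$, the motive $\mc F_j\otimes\mc L(c\epsilon)$ is constant on $s+G\cong G$.
\end{lem}
\begin{proof}
Since $a\ge1$, the fiber of $\mc N$ at $\infty$ is spanned by $e_1$. Choose a linear form $\vartheta$ on the fiber of $\mc M/\mc N$ at $\infty$ which is nonzero both on $e_2$ and on the fiber of $\mc A_j(a\infty)$.

An element $g\in G$ may be viewed as a map $\mc A_j(a\infty)\to\mc N(-(\nu-1)\infty)$. As $\deg\mc N\ge m$, we have $\Ext^1(\mc A_i(a\infty),\mc N(-\nu\infty))=0$ for all $i$. So $g$ extends to a map
\[
\phi_g:\mc M/\mc N\to\mc N(-(\nu-1)\infty)
\]
whose value at $\infty$ is proportional to $\vartheta$. We may choose $\phi_g$ linearly in $g$. Then $1+\phi_g$ is an automorphism of $\mc M$ which sends $s$ to $s+g$. On $\nu\infty$ it is given by
\[
e_i\mapsto e_i+c'\epsilon(g)\vartheta(e_i)z^{\nu-1}e_1,
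\]
for a constant $c'\ne0$.

The family $(\mc M,s+g)$ over $G$ is thus isomorphic to the family obtained from $(\mc M,s)$ by making the inverse change in the framing. This change does not affect the framed sheaf $\mc M/s$. It changes the splitting over $\nu\infty$, and so it adds to $\xi$ the linear form
\[
s'\mapsto\pm c'\epsilon(g)\res_\infty\big(z^{\nu-1}\vartheta(s')\,t^{\nu-2}dt\big).
\]
At every marking $s'$ of $\mc M/s$ this form takes the same value $-c\epsilon(g)$, where $c=\pm c'\vartheta(e_2)\neq0$. By the definition of $\mc G_j$, the motive $\mc G_j\otimes\mc L(c\epsilon)$ is constant on $s+G$. A summand of a constant motive on an affine space is constant, by (M1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmStep}]
Identify $\Sym^d\A^1$ with the space of polynomials $t^d+c_1t^{d-1}+\dots+c_d$, and let $\mathsf p_m$ be the sum of the $m$-th powers of the roots. By the K\"unneth formula,
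\begin{equation}\label{eqKunneth}
\mathsf e\cdot R\Gamma_c(\A^1_\kappa,W_\sigma\otimes\mc L(\lambda t^m))^{\otimes d}\cong R\Gamma_c(\Sym^d\A^1_\kappa,W_\sigma^{(d)}\otimes\mc L(\lambda\mathsf p_m)).
\end{equation}
Suppose that this motive is nonzero. We allow ourselves to enlarge $\kappa$, and consider the following statement.
\begin{itemize}
\item[$(*_j)$] There are a special point $(\mc M,s)$ of $Y'_j$ and $c\in\kappa^\times$ with $R\Gamma_c(s+G,\mc F_j\otimes\mc L(c\epsilon))\ne0$.
\end{itemize}

By Newton's identities, $\mathsf p_m+mc_m$ is a polynomial in $c_1,\dots,c_{m-1}$. So by (M2), there are values of $c_1,\dots,c_{m-1}$ for which $W_\sigma^{(d)}\otimes\mc L(-\lambda mc_m)$ has nonzero integral over the remaining coefficients. The polynomials with these first coefficients form a coset $s+G$ of markings of a suitably framed line bundle. On this coset $\mc F_1=W_\sigma^{(d)}$, and we may take $\epsilon=c_m$. As $\lambda m\ne0$, this proves $(*_1)$.

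Assume $(*_j)$ for some $j<n$. Let $V=\Hom(\mc A_j,\mc M)$, and let $\xi_0\in V^\vee$ extend $c\epsilon$. The restriction of $\widehat{\mc F_j}$ to $\xi_0+G^\perp$ is the Fourier transform of the direct image with compact supports of $\mc F_j\otimes\mc L(\xi_0)$ under $V\to V/G$. That direct image is nonzero by $(*_j)$. So $\widehat{\mc F_j}$ has a nonzero stalk at some geometric point $\xi$ with $\xi|_G=c\epsilon$. By Lemmas \ref{lemUp} and \ref{lemTower}, $\mc F_{j+1}$ has a nonzero stalk at a special point. Lemma \ref{lemEigen} now gives $(*_{j+1})$.

We arrive at $(*_n)$, and on the way we have found a special point at which $\mc F_n$ is nonzero. This contradicts Corollary \ref{corVanish}. Hence \eqref{eqKunneth} is zero.
\end{proof}

\section{Finite-dimensionality over finite fields}\label{secFd}
We assume $D(p)$ throughout this section.

\subsection{Exponential sums}
For a polynomial $g$ in $N$ variables over a field $k$ of characteristic $p$, let
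\[
\phi_g:R\Gamma_c(\A^N_k,\mc L(g))\to R\Gamma(\A^N_k,\mc L(g))
\]
be the map which forgets supports.

\begin{lem}\label{lemSpecialize}
Let $g,h\in k[x_1,\dots,x_N]$. If the motive $R\Gamma_c(\A^N,\mc L(g+\lambda h))$ over $k(\lambda)$ is even (resp.\ odd), then so is the morphism $\phi_g$.
\end{lem}
\begin{proof}
Let $M_\pm$ be the direct images with compact supports of $\mc L(\pm(g+\lambda h))$ on the $\lambda$-line. Cup product and trace give a pairing $M_+\otimes M_-\to\one\langle-N\rangle$. By Poincar\'e duality, its stalk at $0$ is adjoint to $\phi_g$.

Let $\mathsf e$ be an antisymmetrizer (resp.\ a symmetrizer) which kills $M_+^{\otimes d}$ at the generic point. On a neighborhood of $0$, the motive $\mathsf eM_+^{\otimes d}$ is supported at $0$. Writing $i$ for the inclusion of this point, the pairing
\[
\mathsf eM_+^{\otimes d}\otimes M_-^{\otimes d}\langle Nd\rangle\to\one
\]
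therefore factors there through $i_*i^!\one\to\one$. The stalk at $0$ of this last map lies in $\Hom(\one\langle-1\rangle,\one)=\CH^1(\Spec k)\otimes\Lambda=0$. Hence $\phi_g^{\otimes d}\circ\mathsf e=0$.
\end{proof}

\begin{thm}\label{thmExp}
For every field $k$ of characteristic $p$ and every $g\in k[x_1,\dots,x_N]$, the morphism $\phi_g$ has parity $N$.
\end{thm}
\begin{proof}
We use induction on $N$; the case $N=0$ is clear. Write $t=x_N$ and $x=(x_1,\dots,x_{N-1})$. Choose $\delta>\max(2,\deg g)$ prime to $p$. Let $S$ be the $\F_p$-scheme of polynomials
\[
h=\mu(x_1^\delta+\dots+x_{N-1}^\delta)+h_0(x,t),\qquad\mu\ne0,\quad\deg h_0<\delta.
\]
Let $W\in\DM(\A^1\times S)$ be the integral of $\mc L(h)$ over $x$, with compact supports. We check the hypotheses of Theorem \ref{thmStep}.

Condition (a) follows from the K\"unneth formula and Corollary \ref{corDeligne}. The same corollary shows that forgetting supports is an isomorphism on each stalk of $W$, so (b) follows from the inductive hypothesis. By \cite[Section 8]{Del74} and \cite[Section 3.7]{Del80}, the realization of $W$ is $\mc V[1-N]$, with $\mc V$ lisse and pure of rank $(\delta-1)^{N-1}$.

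We claim that $\mc V$ is absolutely irreducible on the geometric fibers over a dense open subset of $S$. Separate the terms $\sum_i(\xi_i+t\eta_i)x_i$ from the rest of $h$. On the part of $\A^2\times S$ where $t_1\ne t_2$, we may use $(\xi+t_1\eta,\xi+t_2\eta)$ as coordinates in place of $(\xi,\eta)$. In these coordinates, $\mc V\boxtimes\mc V$ is, up to shift, the Fourier transform of a lisse sheaf of rank one. So its geometric endomorphisms are scalars. After shrinking $S$, the algebras $\End(\mc V_\sigma)$, for geometric points $\sigma$, form a lisse sheaf $\mc R$ on $S$, and we obtain $\dim H^0(\ol S,\mc R\otimes\mc R)\le1$. Each $\mc V_\sigma$ is semisimple by purity \cite[Section 3.4]{Del80}, so the trace form makes $\mc R$ self-dual. Thus $\mc R$ is geometrically indecomposable. The scalars form a summand of it, so it has rank one. This proves the claim, and (c) holds.

Let $h$ be the generic member of $S$ over $k$, defined over a purely transcendental extension $k'$ of $k$. Then $g+\lambda h$ is a $k'(\lambda)$-point of $S$ lying over the generic point. By Theorem \ref{thmStep}, for suitable $m$ the motive $R\Gamma_c(\A^N,\mc L(g+\lambda h+\lambda t^m))$ has parity $N$ over $\ol{k'(\lambda)}$. By (M2) and Lemma \ref{lemSpecialize}, the morphism $\phi_g$ has parity $N$ over $k'$, and hence over $k$.
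\end{proof}

\begin{cor}\label{corAffine}
Let $U$ be a smooth affine variety over a field of characteristic $p$, with stably trivial tangent bundle. Then $R\Gamma_c(U,\one)\to R\Gamma(U,\one)$ is even or odd.
\end{cor}
\begin{proof}
Embed $U$ in an affine space, with ideal $I$. The conormal module $I/I^2$ is stably free, and we can make it free by adding coordinates. Lift a basis to elements $g_i\in I$. By Nakayama's lemma there is $h\equiv1\pmod I$ such that the $g_i$ generate $I[1/h]$. Adjoin a variable $v$ and the equation $vh=1$. This presents $U$ as the zero fiber of a map $(g_1,\dots,g_c):\A^M\to\A^c$ which is smooth along $U$.

Put $g=\sum y_ig_i$, and let $f:\A^{M+c}\to\A^M$ be the projection. Off $U$, both $f_!\mc L(g)$ and $f_*\mc L(g)$ vanish. Near $U$, they are computed by smooth base change from the Fourier transform of $\one$ on $\A^c$. By Corollary \ref{corFourier}, the natural map between them is an isomorphism, and both are the direct image of $\one_U\langle-c\rangle$. So $\phi_g$ is the twist by $\langle-c\rangle$ of the map in the statement, and Theorem \ref{thmExp} applies.
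\end{proof}

\subsection{Projective varieties}

\begin{lem}\label{lemCover}
Let $X$ be a smooth, projective, geometrically connected variety of dimension $n$ over a finite field. After a finite extension of the field, there are a generically finite surjection $X'\to X$ from a variety of the same kind and a very ample line bundle $L$ on $X'$, such that the complement of any divisor in $|L^2|$ has stably trivial tangent bundle.
\end{lem}
\begin{proof}
Let $B$ be an abelian variety of dimension $n$. Let $L$ be a very ample line bundle on $X\times B$ such that the sections of $T_X\otimes L^2$ generate its first-order jets. A general section has smooth zero locus of dimension $n$. On a fiber $\{x\}\times B$, the top Chern class of $T_X\otimes L^2$ has positive degree. So some component $X'$ of the zero locus dominates $X$. In $K_0(X')$ we have $[T_{X'}]=[T_X]+n-[T_X\otimes L^2]$. This equals $n$ on any open set where $L^2$ is trivial, and the complements in question are affine.
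\end{proof}

For a smooth ample divisor $H\subset X$ defined over $\F_{q^e}$, let $Q_H$ be the characteristic polynomial of the Frobenius of $\F_{q^e}$ on the cokernel of $H^{n-1}(\ol X,\Q_\ell)\to H^{n-1}(\ol H,\Q_\ell)$. We need the following consequence of Deligne's gcd theorem.

\begin{prop}[{\cite[Th\'eor\`eme 4.5.1]{Del80}; see also \cite{KM74}}]\label{propGcd}
Let $X\subseteq\PP^M$ be smooth, projective and geometrically connected of dimension $n\ge2$ over $\F_q$, and fix a sufficiently general Lefschetz pencil of quadric sections defined over $\F_q$. For every $\alpha\in\ol\Q_\ell$ there is a smooth member $H$ of the pencil, defined over some $\F_{q^e}$, such that $Q_H(\alpha^e)\ne0$.
\end{prop}

\begin{thm}\label{thmKimura}
Assume $D(p)$. The motive of every smooth projective variety $X$ over a finite field of characteristic $p$ is finite-dimensional.
\end{thm}
\begin{proof}
We use induction on $n=\dim X$. The case $n\le1$ is in \cite{Kim05}, so let $n\ge2$. Finite-dimensionality can be checked after extending the base field \cite[Theorem 2]{Via17}, and in Lemma \ref{lemCover} the motive $\mf h(X)$ is a summand of $\mf h(X')$. So we may assume that $X$ is defined over $\F_q$ and has a pencil as in Proposition \ref{propGcd}, and that the complement of each member has stably trivial tangent bundle.

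Let $\mc I$ be the ideal of sums of an even and an odd morphism. It contains every morphism which factors through a finite-dimensional motive. Let $F$ be the Frobenius endomorphism of $\mf h(X)$. The polynomials $P$ such that $P(F)\in\mc I$, after some finite extension of $\F_q$, form an ideal $\mf a\subseteq\Lambda[T]$. By Lemma \ref{lemIdeal}, it is enough to show that $1\in\mf a$.

Let $H$ be a smooth member of the pencil over $\F_{q^e}$, and work over that field. Write $F'$ for its Frobenius, which commutes with all maps of Chow motives and equals $F^e$ on $\mf h(X)$. Put $U=X-H$. There are distinguished triangles
\[
R\Gamma_c(U,\one)\to\mf h(X)\xrightarrow{\ \rho\ }\mf h(H),\qquad
\mf h(H)\langle-1\rangle\xrightarrow{\ \gamma\ }\mf h(X)\to R\Gamma(U,\one).
\]
By the weak and hard Lefschetz theorems, in cohomology $Q_H(F')$ kills the cokernel of $\rho$, and $Q_H(q^{-e}F')$ kills the kernel of $\gamma$.

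By induction $\mf h(H)$ is finite-dimensional. By Proposition \ref{propNil}, $F'$ satisfies a nonzero polynomial on it. So $\mf h(H)=B_1\oplus B_2$, where $Q_H(F')^c=0$ on $B_1$ for some $c$, and $Q_H(F')$ is invertible on $B_2$. The component $\rho_2:\mf h(X)\to B_2$ is surjective in cohomology. By $D(p)$ it has a section modulo homological equivalence, and by Proposition \ref{propNil} applied to $B_2$ it has an actual section $\varsigma$. Put
\[
u=Q_H(F')^c\circ(1-\varsigma\rho_2).
\]
Then $\rho u=0$, and $u\equiv Q_H(F')^c$ modulo $\mc I$. The dual argument gives an endomorphism $u'$ of $\mf h(X)$ with $u'\gamma=0$ and $u'\equiv Q_H(q^{-e}F')^c$ modulo $\mc I$.

By the two triangles, $u'u$ factors through $R\Gamma_c(U,\one)\to R\Gamma(U,\one)$. So $u'u\in\mc I$ by Corollary \ref{corAffine}. This shows that
\begin{equation}\label{eqInIdeal}
\big(Q_H(T^e)\,Q_H(q^{-e}T^e)\big)^c\in\mf a.
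\end{equation}
The roots of the first factor have weight $n-1$, and those of the second have weight $n+1$. Given $\alpha\in\ol\Q_\ell$, apply Proposition \ref{propGcd} to $\alpha/q$ if $\alpha$ has weight $n+1$, and to $\alpha$ otherwise. We obtain a polynomial \eqref{eqInIdeal} which does not vanish at $\alpha$. Hence $1\in\mf a$.

This proves the theorem with coefficients in $\Lambda$. To pass to rational coefficients, note that the projector onto even cohomology is algebraic over $\Q$ \cite{KM74}. It lifts to rational equivalence by Proposition \ref{propNil}. The two resulting summands are even and odd, since this can be checked after extending scalars to $\Lambda$.
\end{proof}

\section{The Beilinson--Bloch conjecture}\label{secBB}

Given Theorem \ref{thmKimura}, the projective case of the next result follows by the argument of \cite{Kah03}, which we include.

\begin{thm}\label{thmBeilinson}
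Assume $T(p)$. Then \eqref{eqCl} is bijective for every smooth variety $X$ over a finite field of characteristic $p$, and every $i$.
\end{thm}
\begin{proof}
Recall that $T(p)$ implies $D(p)$. Let $M$ be a Chow motive. It is finite-dimensional by Theorem \ref{thmKimura}, so $F$ satisfies a nonzero polynomial on $M$. Write $M=M'\oplus M''$, with $F-1$ nilpotent on $M'$ and invertible on $M''$. Since $F$ acts as the identity on $\Hom(\one,M'')$, this group is zero. By $T(p)$, there is a map $\one^{\oplus b}\to M'$ which is an isomorphism in cohomology. It is invertible modulo homological equivalence by $D(p)$, and so it is invertible by Proposition \ref{propNil}. Hence $\Hom(\one,M)\to H^0(M)^{F\sim1}$ is bijective.

By Lemma \ref{lemPres} and the exactness of generalized eigenspaces, the same holds for every motive of weights $\ge0$. Apply this to $R\Gamma(X,\one)\langle i\rangle$.
\end{proof}

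The hypothesis of Broe's criterion is now satisfied by every family. We repeat the short deduction of \eqref{eqBB}, following \cite{Jan90} and \cite[Section 4]{Bro25a}, because we also want the version with $\ell$-adic coefficients.

\begin{thm}\label{thmBB}
Assume $T(p)$. Then the Beilinson--Bloch conjecture holds, with rational and with $\ell$-adic coefficients, for every smooth projective variety $X$ over a global field $K$ of characteristic $p$.
\end{thm}
\begin{proof}
Let $C$ be the smooth projective curve with function field $K$. Extend $X$ to a smooth projective morphism $f:Y\to U$, where $j:U\to C$ is an affine open subscheme. The sheaf $\mc V=R^{2i-1}f_*\Q_\ell(i)$ is pure of weight $-1$. By \cite[Th\'eor\`eme 3.2.3]{Del80}, the group $H^a(\ol C,j_*\mc V)$ is pure of weight $a-1$. The trace formula therefore gives
\[
\ord_{s=i}L(H^{2i-1}(X_{\ol K},\Q_\ell),s)=\dim H^1(\ol C,j_*\mc V)^{F\sim1}.
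\]
The group $H^1(\ol C,j_*\mc V)$ is the weight zero part of $H^1(\ol U,\mc V)$, by \cite[Section 1.8]{Del80}. As $U$ is affine, the Leray spectral sequence identifies $H^1(\ol U,\mc V)$ with the kernel of $H^{2i}(\ol Y,\Q_\ell(i))\to H^{2i}(X_{\ol K},\Q_\ell(i))$. Theorem \ref{thmBeilinson} for $Y$ now gives
\begin{equation}\label{eqKernel}
\ker\big(\CH^i(Y)\otimes\Q_\ell\to H^{2i}(X_{\ol K},\Q_\ell(i))\big)\cong H^1(\ol C,j_*\mc V)^{F\sim1}.
\end{equation}
Let $Y_u$ be a closed fiber. By smooth proper base change and Theorem \ref{thmBeilinson} for $Y_u$, the left side of \eqref{eqKernel} is also the kernel of $\CH^i(Y)\otimes\Q_\ell\to\CH^i(Y_u)\otimes\Q_\ell$. So it is defined over $\Q$. The isomorphisms \eqref{eqKernel} are compatible with shrinking $U$, and $\CH^i(X)$ is the colimit of the groups $\CH^i(Y)$. Both versions of the conjecture follow.
\end{proof}

\begin{thm}\label{thmEquiv}
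The three statements of Theorem \ref{thmEquivIntro} are equivalent.
\end{thm}
\begin{proof}
By Theorem \ref{thmBB}, (i) implies (ii) and (iii). Conversely, assume (ii) or (iii). Let $Y$ be a smooth projective variety over $\F_p$. Let $C$ be a smooth, projective, geometrically connected curve over $\F_p$, with function field $K$. Then
\begin{equation}\label{eqConstant}
\ord_{s=j}L(H^{2j-1}(Y_{\ol K},\Q_\ell),s)=\dim\big(H^{2j-1}(\ol Y,\Q_\ell)\otimes H^1(\ol C,\Q_\ell)(j)\big)^{F\sim1}.
\end{equation}

First take $C=\PP^1$. Then \eqref{eqConstant} is zero, and $\CH^j(Y)$ injects into $\CH^j(Y_K)$. Under (ii), this shows that \eqref{eqCl} is injective for $Y$. Under (iii), it shows that rational and homological equivalence agree on $Y$. By $D(p)$ the intersection pairing on $\CH^\bullet(Y)$ is then nondegenerate, and again \eqref{eqCl} is injective.

Next take $C$ to be an elliptic curve $E$, and put $M=\mf h(Y)\otimes\mf h^1(E)$, here with rational coefficients. The group
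\[
\CH^j(Y\times E)=\CH^j(Y)\oplus\CH^j(M)\oplus\CH^{j-1}(Y)
\]
surjects onto $\CH^j(Y_K)$. The third summand maps to zero and the second to homologically trivial classes. The first injects into cohomology, even after tensoring with $\Q_\ell$. So, with either choice of coefficients, the second summand surjects onto the homologically trivial classes. Hence $\dim\CH^j(M)$ is at least \eqref{eqConstant}, which is the dimension of the target of \eqref{eqCl} for $M$. That map is injective by the previous paragraph, so it is bijective.

Finally, let $X$ be any smooth projective variety over $\F_p$, and take $Y=X\times E$. The Lefschetz motive is a summand of $\mf h^1(E)\otimes\mf h^1(E)$, so $\mf h(X)\langle-1\rangle$ is a summand of $M$. Therefore \eqref{eqCl} is surjective for $X$, and $T(p)$ holds.
\end{proof}

\end{document}
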